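# Linear-size induced-universal graphs for planar graphs and all proper minor-closed classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$-vertex planar graphs have adjacency labels of $\log_2 n+O(1)$ bits. Equivalently, some graph with $O(n)$ vertices contains every $n$-vertex planar graph as an induced subgraph. The same holds for every proper minor-closed class and for $(g,k)$-planar graphs. The proof uses neither product structure nor the graph minor structure theorem.

## 1. Introduction

An *adjacency labelling scheme* for a graph class assigns binary labels to the vertices of each graph in the class, so that one fixed function decides adjacency from two labels. Distinct labels of length $f(n)$ correspond to an induced-universal graph with $2^{f(n)}$ vertices [12]. Logarithms are binary.

Dujmović, Esperet, Gavoille, Joret, Micek and Morin [6] gave labels of $\log n+O(\sqrt{\log n\log\log n})$ bits for planar graphs, and asked for the true lower-order term. The known bounds on that term are as follows.

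| Class | Earlier bound | Best previous bound |
|---|---|---|
| planar | $O(\sqrt{\log n})$, Gawrychowski–Janczewski [11] | $O(\log\log n)$, Rotbart [14] |
| proper minor-closed | $O(\log^{3/4}n)$, Dujmović et al. [7] | $O(\sqrt{\log n\log\log n})$, Rotbart [14] |
| bounded treewidth | $O(\log\log n)$, Gavoille–Labourel [10] | $O(\log\log^* n)$, Rotbart [15] |
| forests | $O(\log^* n)$, Alstrup–Rauhe [3] | $O(1)$, Alstrup–Dahlgaard–Knudsen [2] |

The planar bounds also hold for *$(g,k)$-planar* graphs, which can be drawn on a surface of Euler genus at most $g$ with at most $k$ crossings per edge. Whether $\log n+O(1)$ bits suffice for planar graphs is stated as open in [14]. We show that they do.

**Theorem 1.** *Let $\mathcal G$ be a proper minor-closed class, or the class of $(g,k)$-planar graphs for fixed $g$ and $k$. Then $\mathcal G$ has an adjacency labelling scheme with labels of $\log n+O(1)$ bits. For every $n$, some graph with $O(n)$ vertices contains every $n$-vertex member of $\mathcal G$ as an induced subgraph.*

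Both bounds are optimal up to the constants. The theorem covers all three families listed in the general theorem of [6], though not arbitrary subgraphs of the strong products considered there. The constants are very large, and we make no claim about running time.

### Conventions and a reformulation

Write $[m]=\{0,\dots,m-1\}$. For an edge set $F$, let $V(F)$ be its set of ends. Fix $t\ge4$; implied constants may depend on $t$. We use two classical results.

* **Mader [13].** There is an integer $\delta$ such that every $K_t$-minor-free graph on $m$ vertices has at most $\delta m$ edges. Put $c=2\delta$.
* **Beck–Fiala [4].** Finitely many real vectors of $\ell_1$-norm at most $M$ can be given signs so that every coordinate of their signed sum has absolute value at most $2M$.

An object is *determined* by some data if it is the value on those data of a function that does not depend on the input graph. Auxiliary bits are called *advice*. We make advice self-delimiting, at a constant-factor cost in its length.

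**Theorem 2.** *For every $n$ there is a family $\mathcal S_n$ of $O(n)$ sets with the following property. Every $K_t$-minor-free graph $G$ with at most $n$ vertices, none isolated, has a map $S:V(G)\to\mathcal S_n$ such that distinct vertices $u,v$ are adjacent exactly when $S(u)\cap S(v)\neq\emptyset$.*

This implies Theorem 1 for minor-closed classes. Each $S(v)$ is nonempty, so vertices with the same set form a clique, of size at most $c+1$. Hence the intersection graph of $c+1$ copies of $\mathcal S_n$, together with $n$ isolated vertices, is induced-universal. For labels, round $n$ up to $2^p$ and number the vertices of this graph with exactly $p+C$ bits, where $C$ is a constant. The decoder reads $p$ from the label length. Section 7 treats $(g,k)$-planar graphs.

### Outline

The sets $S(v)$ lie in a rectangle of area $O(n)$. Each vertex gets a *rank* $\rho$, and we show that only $n2^{-\rho+O(\rho^{0.7}+1)}$ sets are ever assigned to vertices of rank $\rho$. There are three steps.

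1. We partition the edges at every scale so that each vertex is cut at few scales above its rank. The edges at a vertex then have nearly equal binary addresses.
2. We build a hierarchy of pieces, each with at most $c$ distinguished *apices*. A vertex is a non-apex in few pieces, and one address serves it in all of them.
3. We pack the pieces into rectangles in which apices occupy whole columns. Level $i$ loses a factor of only $1+O(2^{-i})$ in area.

Recursive divisions go back to Frederickson [9], and multilevel clustering for labels to [3]. Rounded lengths and aligned positions are used in [2]. Hashing with few choices [8] is used for labels in [15].

## 2. Three tools

Djidjev [5] proved a separator theorem with vertex costs for planar graphs. The version below follows by adding costs to the argument of Alon, Seymour and Thomas [1].

**Lemma 3.** *Let $F$ be $K_t$-minor-free, with vertex weights $w\ge0$ and vertex costs $a>0$. Put $r=(t\sum_v a(v)^2)^{1/2}$. There is a set $X$ of cost at most $tr$ such that every component of $F-X$ has at most half the total weight.*

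*Proof.* We start with a dichotomy. Let $F'\subseteq F$ and $A_1,\dots,A_k\subseteq V(F')$, with $1\le k\le t$. Then either a connected set in $F'$ of cost at most $r$ meets every $A_i$, or there is a set $Z$ of cost at most $r$ such that no component of $F'-Z$ meets every $A_i$.

To see this, take $k$ copies of $F'$, and for $i<k$ join copies $i$ and $i+1$ of each vertex of $A_i$. Consider the paths from the first copy of $F'$ to the last copy of $A_k$. If one costs at most $r$, project it to $F'$. Otherwise let $D(x)$ be the least cost of a path from the first copy to $x$, including both ends. For each $\lambda\in(0,r]$, the set $\{x:D(x)-a(x)<\lambda\le D(x)\}$ meets all the paths considered. Its average cost over $\lambda$ is at most $k\sum_v a(v)^2/r\le r$. Project a cheapest such set to obtain $Z$.

Suppose the lemma fails. Then for each $X$ of cost at most $tr$, the graph $F-X$ has a unique component $\Gamma(X)$ with more than half the weight. Consider a set $X$ together with disjoint, connected, pairwise adjacent sets $C_1,\dots,C_k$ such that
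$$X\subseteq\textstyle\bigcup_i C_i,\qquad a(X\cap C_i)\le r,\qquad C_i\cap\Gamma(X)=\emptyset .$$
Necessarily $k<t$, and $X=\emptyset$, $k=0$ is one such configuration. Choose one with $|\Gamma(X)|$ minimum, and then with $k$ minimum. Let $A_i$ be the set of vertices of $\Gamma(X)$ with a neighbour in $C_i$. No $A_i$ is empty, since otherwise we could discard $C_i$ and $X\cap C_i$.

Suppose a nonempty connected subset of $\Gamma(X)$ of cost at most $r$ meets every $A_i$. (For $k=0$, any single vertex does.) Adding it to $X$ and taking it as $C_{k+1}$ shrinks $\Gamma(X)$, a contradiction.

So there is $Z\subseteq\Gamma(X)$ of cost at most $r$ such that $\Gamma'=\Gamma(X\cup Z)$ misses some $A_i$. Let $C_i'$ be the component of $F-\Gamma'-\bigcup_{l\ne i}C_l$ containing $C_i$. Put
$$X'=(X\setminus C_i)\cup(Z\cap C_i'),\qquad U=\Gamma(X)\setminus C_i'.$$
Then $\Gamma'\subseteq U\subsetneq\Gamma(X)$, because $A_i\subseteq C_i'$.

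Suppose $u\in U$ has a neighbour $v\notin U\cup X'$. As $v\in X\cup\Gamma(X)$, we have $v\in C_i'$. As $u\notin C_i'$, we have $u\in\Gamma'$. Hence $v\in X\cup Z$, and $v\notin X'$ forces $v\in C_i$. Then $u\in A_i\cap\Gamma'$, which is impossible. It follows that $\Gamma'\subseteq\Gamma(X')\subseteq U$. Replacing $X,C_i$ by $X',C_i'$ contradicts minimality. ∎

The next lemma rests on the standard count of neighbourhoods in minor-free graphs. The case $D>0$ is needed only in Section 7.

**Lemma 4.** *Fix $D\geq 0$. Let $\mathcal B$ be a family of subsets of $Z$, with repetitions allowed. Suppose its incidence graph becomes $K_t$-minor-free after deleting at most $D$ edges at each element of $Z$. Let $A$ be a list of at most $c$ elements of $Z$. Then $Z$ has a linear order starting with $A$ such that, when the members of $\mathcal B$ are written as increasing lists, each $v\notin A$*

1. *occurs after position $c$ in $O(1)$ members, and*
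2. *is the last entry of $O(1)$ distinct prefixes of members.*

*Proof.* Let $A\subsetneq Y\subseteq Z$, and consider the traces $\beta\cap Y$ for $\beta\in\mathcal B$. Suppose $b$ members have traces larger than $c$, of total size $s$. Then $2\delta b\le s\le\delta(b+|Y|)+D|Y|$, so $s=O(|Y|)$.

There are also only $O(|Y|)$ distinct traces. Set aside the at most $D|Y|$ members that have a deleted edge to $Y$. Process the others in turn, and whenever a trace contains a pair not yet joined, join one such pair by an edge. This produces a $K_t$-minor-free graph on $Y$. At most $\delta|Y|$ members produce an edge, and the traces of the remaining ones are cliques. The graph is $2\delta$-degenerate, so it has $O(|Y|)$ cliques.

Since $|Y|\le(c+1)|Y\setminus A|$, some $v\in Y\setminus A$ lies in $O(1)$ members with large trace and in $O(1)$ distinct traces of size at most $c$. Starting with $Y=Z$, put such a $v$ last in $Y$, delete it from $Y$, and repeat. ∎

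To *round an integer up with error $\eta$* means to round it up to an integer with at most $\lceil\log(2/\eta)\rceil$ significant binary digits. This multiplies it by at most $1+\eta$. There are $O(b/\eta)$ such rounded integers below $2^b$.

**Lemma 5.** *Let $J$ be a sufficiently large integer. Suppose some items have distinct names, which are binary strings of length at most $J^2$, and positive integer sizes with sum $s\le2^{J^2}$. The items can be given disjoint intervals in $[\lfloor(1+1/J)s\rfloor]$, each at least as long as the item's size, so that each interval is determined by the item's name and $O(\log J)$ advice bits.*

*Proof.* Put $\varepsilon=1/(8J)$. For each $m\le2^{J^2+1}$, let $m'=\lfloor(1+\varepsilon)m\rfloor$, and choose $J^4$ independent random maps from all possible names to $[m']$. Note that $(m-1)/m'\le1/(1+\varepsilon)$. So the probability that some $k\le m$ names have fewer than $k$ images in total is at most
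$$\sum_{k\ge1}\bigl(2^{J^2+1}m'(1+\varepsilon)^{-J^4}\bigr)^k<1 .$$
Fix maps for which this does not happen. By Hall's theorem, any set of at most $m$ names can be sent injectively to $[m']$, each name using one of these maps.

Round the sizes up with error $\varepsilon$, and group the items by rounded size. There are $O(J^3)$ groups. Round the number of items in a group up with error $\varepsilon$, obtaining $m$. Give the group $m'$ consecutive slots of its rounded size, and assign its items to slots as above.

Place the groups one after another, rounding each starting point up with error $J^{-5}$. The total length is at most $(1+\varepsilon)^3(1+J^{-5})^{O(J^3)}s\le(1+1/J)s$. An item's advice consists of its rounded size, $m$, the start of its group, and the index of its map. ∎

## 3. Ranks, and partitions at all scales

From now on $G$ is as in Theorem 2, and has at least one edge.

**Lemma 6.** *There are ranks $\rho:V(G)\to\mathbb Z_{\ge0}$ and partitions $\mathcal P_1,\mathcal P_2,\dots$ of $E(G)$ with the following properties. Here $m_k(v)$ is the number of parts of $\mathcal P_k$ containing an edge at $v$.*

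* **(a)** $\sum_v2^{\rho(v)}\le3n$.
* **(b)** *For each $F\in\mathcal P_k$, we have $\sum_{v\in V(F)}2^{\min(\rho(v),k)}=O(k^62^k)$.*
* **(c)** *For each vertex $v$ and integer $h\ge\rho(v)$,*
$$\prod_{k>h}m_k(v)\le\frac{h+1}{h+1-\rho(v)} .$$

*Proof.* Start with all ranks zero and all partitions trivial. Let $w_k(v)=2^{\min(\rho(v),k)}$, using the current ranks. Let $T_k=K^2k^62^k$, where $K$ is a large constant. While some $F\in\mathcal P_k$ has $W:=w_k(V(F))>3T_k$, do the following.

*Split.* Apply Lemma 3 to $F$ with weights $w_k$ and costs $\sqrt{w_k}$. We obtain a separator $X$ with
$$\sum_{v\in X}\sqrt{w_k(v)}=O(\sqrt W).\tag{1}$$
Group the components of $F-X$ into two sets $U_1,U_2$, each of weight at most $2W/3$. In $\mathcal P_k$, split $F$ into the edges with an end in $U_1$ and the remaining edges.

*Promote.* For every $v\in X$ with $\rho(v)<k$, raise its rank to $\rho'(v)=\lceil(\rho(v)+k)/2\rceil$.

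The function $f_k(x)=\max(0,x-\sqrt{T_kx})$ is nondecreasing and 1-Lipschitz. Consider the potential
$$\Phi=\sum_v2^{\rho(v)}+\sum_{k\ge1}k^{-3}\sum_{F\in\mathcal P_k}f_k\bigl(w_k(V(F))\bigr).$$
Initially $\Phi\le3n$. We analyse one step, writing $\Delta=\sqrt{2^kW}$.

By (1), $w_k(X)=O(\Delta)$. The two new parts have their ends in $U_1\cup X$ and $U_2\cup X$, respectively. These sets each have weight at least $W/3>T_k$, and their weights sum to $W+w_k(X)$. So the split lowers $\Phi$ by at least
$$k^{-3}\bigl((2/\sqrt3-1)\sqrt{T_kW}-w_k(X)\bigr)\ge K\Delta/7-O(\Delta).$$

Promoting $v$ changes $w_l(v)$ only when $l>\rho(v)$. For such $l$, every earlier split in $\mathcal P_l$ whose separator contained $v$ raised the rank of $v$. Hence $m_l(v)\le\rho(v)+2\le l+1$. The promotion therefore raises $\Phi$ by at most
$$\Bigl(1+\sum_{l\geq1}\frac{l+1}{l^3}\Bigr)2^{\rho'(v)}\le4\sqrt{2^{k+1}w_k(v)} .$$
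By (1), all the promotions together cost $O(\Delta)$. For large $K$, each step lowers $\Phi$ by at least 1. So the process stops, and then (a) and (b) hold.

For (c), let $h$ be at least the final rank of $v$. Suppose $v$ lies in the separator of $s$ splits at scales $k>h$. Each of them at most doubles the product in (c). Each also at least halves $h+1-\rho(v)$, which starts at $h+1$ and never increases. So the product is at most $2^s\le(h+1)/(h+1-\rho(v))$. ∎

Fix these ranks and partitions.

## 4. The hierarchy of pieces

### 4.1 Scales, bridges and pieces

Let $j^*$ be a sufficiently large constant. Implied constants in Sections 4 and 5 are independent of $j^*$ and of the level $i$. We may assume that $n$ is large.

Start from $\lceil2\log(3n)\rceil$ and iterate $x\mapsto\lceil\log x\rceil^{10}$ as long as the value is at least $j^*$. List the values as $j_0<\dots<j_L=\lceil2\log(3n)\rceil$. Then $j^*\le j_0\le2^{j^*}$ and $j_{i+1}\ge4j_i$. When considering two consecutive levels, we write
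$$j=j_i,\qquad J=j_{i+1},\qquad\text{so that}\quad j^{0.1}-1<\log J\le j^{0.1}.\tag{2}$$
In particular, any fixed power of $j$ is at most $J$, and any fixed power of $J$ is at most $2^{\sqrt j}$.

Let $Z_i=\{v:\rho(v)>j_i/2\}$. By Lemma 6(a), $Z_L=\emptyset$. *Link* two edges if they share an end outside $Z_i$. The classes of the equivalence relation generated by these links are the *$i$-bridges*. The *attachments* of an $i$-bridge $\beta$ are the vertices of $V(\beta)\cap Z_i$. We use four properties.

* **(B1)** The $i$-bridges refine the $(i+1)$-bridges.
* **(B2)** A vertex outside $Z_i$ belongs to exactly one $i$-bridge.
* **(B3)** For $k>j_i$, each $i$-bridge lies in one part of $\mathcal P_k$.
* **(B4)** The attachment sets of the $i$-bridges satisfy the hypothesis of Lemma 4.

The first two are immediate. For (B3), apply Lemma 6(c) with $h=j_i$: if $v\notin Z_i$, the product is less than 2. For (B4), the incidence graph arises from $G$ by contracting the components of $G-Z_i$ and subdividing the edges inside $Z_i$. It is therefore $K_t$-minor-free.

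For $i=L,\dots,0$ we partition $E(G)$ into *$i$-pieces*. Each $i$-piece $P$ is a union of $i$-bridges. It has a list $A_P$ of at most $c$ distinct vertices of $V(P)\cap Z_i$, called its *apices*. Its other vertices are *ordinary in $P$*. Put
$$\omega(P)=\sum_{v\text{ ordinary in }P,\ \rho(v)<j_i}2^{\rho(v)},$$
and let $d_P$ be the least integer with $d_P\ge j_i/4$ and $2^{d_P}\ge\omega(P)$. We maintain three invariants.

* **(P1)** $d_P\le j_i+\sqrt{j_i}$, and at most $j_i^7$ ordinary vertices of $P$ have rank at least $j_i$.
* **(P2)** A vertex of rank less than $j_i$ is ordinary in at most $j_i$ of the $i$-pieces.
* **(P3)** $\sum_P2^{d_P}\le j_in$, summed over all $i$-pieces.

The only $L$-piece is $E(G)$, with no apices. It satisfies the invariants by Lemma 6(a). For the rest of this section, suppose the $(i+1)$-pieces are given.

### 4.2 Cells

For $j<k\le2J$ we will choose a bit for every part of $\mathcal P_k$. Let $b_k(e)$ be the bit of the part containing the edge $e$. These bits are chosen afresh for each level $i$, but they are common to all $(i+1)$-pieces.

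Let $P$ be an $(i+1)$-piece and let $j\le k\le d_P$. A *$k$-cell* of $P$ is a class of edges of $P$ with the same string $(b_l(e))_{k<l\le d_P}$. This string is the *address* of the cell. By (B3), each $i$-bridge lies in one $j$-cell.

**Lemma 7.** *The bits can be chosen so that, for every $k$-cell $C$ of every $(i+1)$-piece $P$,*
$$\sum\bigl\{2^{\rho(v)}:\ v\in V(C)\text{ ordinary in }P,\ \rho(v)\le k,\ \rho(v)<J\bigr\}\le J^{11}2^k .$$

*Proof.* Let $v$ be ordinary in $P$, with $\rho(v)<J$. Call two edges of $P$ at $v$ equivalent if they lie in the same part of $\mathcal P_l$ for all $l>\rho(v)$. By Lemma 6(c), there are at most $\rho(v)+1\le J$ classes. On one edge of each class, put a marker of rank $\rho(v)$ and mass $2^{\rho(v)}$. By (P2), $v$ has at most $J^2$ markers over all pieces.

Let $\mu_k(F)$ be the total mass of the markers of rank at most $k$ on an edge set $F$. Each vertex in the sum in the lemma has such a marker in $C$. So it suffices to bound $\mu_k(C)$.

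Choose the bits for $k=2J,\dots,j+1$ in turn. At step $k$, associate with each $F\in\mathcal P_k$ the vector $(\mu_k(F\cap C))_C$. Here $C$ ranges over the $k$-cells of all pieces with $d_P\ge k$. By Lemma 6(b), this vector has $\ell_1$-norm at most $J^2\cdot O(k^62^k)\le J^92^k$.

Take the Beck–Fiala signs as the bits. Every $(k-1)$-cell $C'$ inside a $k$-cell $C$ then satisfies
$$\mu_{k-1}(C')\le\tfrac12\mu_k(C)+J^92^k .$$
For each piece, the ratio $\mu_k(C)/2^k$ is at most $J$ when $k=d_P$. It grows by at most $2J^9$ in each of at most $2J$ steps, so it stays below $J^{11}$. ∎

### 4.3 Children

Fix an $(i+1)$-piece $P$. Call an ordinary vertex of $P$ *heavy* if its rank exceeds $j-\sqrt j$, and *light* otherwise. Heavy vertices and apices of $P$ lie in $Z_i$.

Apply Lemma 4 to the attachment sets of the $i$-bridges in $P$, with $A=A_P$. For each such bridge $\beta$, list its attachments in the resulting order. Let $\alpha(\beta)$ be the shortest prefix containing all the attachments that are heavy or in $A_P$. The *children* of $P$ are of two kinds.

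* If $|\alpha(\beta)|>c$, then $\beta$ is a *solitary* child. Its apices are its first $c$ attachments. The last entry of $\alpha(\beta)$ is heavy, and is ordinary in this child.
* The other bridges are grouped by their $j$-cell and their list $\alpha(\beta)$. Each group forms a *grouped* child, with apex list $\alpha(\beta)$.

The $i$-pieces are the children of all the $(i+1)$-pieces. For a child $R$ of $P$, the vertices of $A_P\cap V(R)$ form an initial segment of $A_R$. In particular, a vertex ordinary in $R$ is ordinary in $P$.

**Lemma 8.** *Let $v$ be ordinary in $P$. Then $v$ is ordinary in $O(1)$ solitary children. If $v$ is heavy, it is ordinary in no grouped child. If $v$ is light, it is ordinary in $O(\sqrt j)$ grouped children, and these have $O(1)$ distinct apex lists.*

*Proof.* By (B2) we may assume $v\in Z_i$. The first claim is Lemma 4(1), and the second follows from the definition of $\alpha$.

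If $v$ is ordinary in a grouped child $R$, it occurs after $A_R$ in some attachment list. So $A_R$ is an initial segment, of length at most $c$, of one of the $O(1)$ prefixes ending in $v$. Finally, by Lemma 6(c) with $h=j$, a light vertex meets at most $(j+1)/(\sqrt j+1)\le\sqrt j$ of the $j$-cells of $P$. ∎

We now verify the invariants at level $i$.

**(P1).** A solitary child $R$ lies in one part of $\mathcal P_{j+1}$. By Lemma 6(b), $\omega(R)\le j^72^j$, and $R$ has at most $j^7$ vertices of rank at least $j$. The ordinary vertices of a grouped child $R$ are all light, so Lemma 7 gives $\omega(R)\le J^{11}2^j$. In both cases $d_R\le j+\sqrt j$, by (2).

**(P2).** A vertex of rank less than $j$ is outside $Z_{i+1}$, so it belongs to one $(i+1)$-piece. By Lemma 8, it is ordinary in $O(\sqrt j)\le j$ of the $i$-pieces. With Lemma 6(a), this also gives $\sum_R\omega(R)=O(n\sqrt j)$.

**(P3).** Count the heavy vertices meeting one $j$-cell. By Lemma 7, at most $J^{11}2^{\sqrt j}$ have rank at most $j$. For $j<k<J$, at most $J^{11}$ have rank $k$: such a vertex forces $k\le d_P$, and Lemma 7 applies to the enclosing $k$-cell. At most $J^7$ have rank at least $J$. The total is at most $J^{12}2^{\sqrt j}$.

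Each solitary child in the cell has a heavy ordinary vertex. Each grouped child in the cell is specified by its apex list, which either lies in $A_P$ or ends in a heavy vertex. By Lemma 4, the cell contains at most $J^{13}2^{\sqrt j}$ children. So the number of $i$-pieces is at most
$$J^{13}2^{\sqrt j}\sum_P2^{d_P-j}\le J^{14}2^{\sqrt j-j}n\le2^{-j/4}n .$$
Hence $\sum_R2^{d_R}\le2\sum_R(\omega(R)+2^{j/4})=O(n\sqrt j)\le jn$.

### 4.4 Words, names and keys

The *word* of a child $R$ of $P$ is $\sigma(R)=(z_1,\dots,z_s,R)$, where $z_1,\dots,z_s$ are the entries of $A_R\setminus A_P$ in order.

Let $v$ be ordinary in $P$. Each child $R$ with $v\in V(R)$ gives a *word of $v$*. This is the prefix of $\sigma(R)$ ending in $v$ if $v\in A_R$, and all of $\sigma(R)$ otherwise. By Lemmas 4 and 8, $v$ has $O(1)$ distinct words ending in $v$, and $O(\sqrt j)$ other words.

A *token* is a vertex or a solitary child that occurs in some $\sigma(R)$. We say that $v$ *uses* the tokens in its words. By the same lemmas, $v$ uses $O(1)$ tokens.

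Every token in $\sigma(R)$ has a heavy user, namely the last entry of $\alpha(\beta)$ for any bridge $\beta\subseteq R$. Choose a user of maximum rank as the token's *owner*. Owners are therefore heavy.

Give each heavy vertex $y$ a *code* that identifies it within $P$.

* If $\rho(y)\ge J$, the code is a serial number below $J^7$, which is possible by (P1).
* Otherwise put $h=\max(\rho(y),j)\le d_P$, and choose an $h$-cell $C$ of $P$ with $y\in V(C)$. The code consists of $h$, the address of $C$, and a serial number among the heavy vertices of $V(C)$ with this value of $h$. By Lemma 7, there are at most $J^{11}2^{\sqrt j}$ of these.

The *name* of a token is its owner's code, followed by its index among the tokens that the owner uses. The *name* of a grouped child is the address of its $j$-cell. Flags distinguish the cases. Names have $O(J)\le J^2$ bits, and distinct tokens have distinct names.

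For every vertex $v$, fix once and for all an edge $e_v$ of $G$ at $v$. It need not lie in $P$. If $v$ is ordinary in $P$ and $\rho(v)<J$, the *key of $v$ in $P$* is
$$\bigl(b_k(e_v)\bigr)_{\max(\rho(v),j)<k\le d_P}.$$
If $\rho(v)\ge J$, the key is empty. Because the bits are common to all pieces, (P1) gives the following fact.

**(K)** *If $\rho(v)<J$, the keys of $v$ in all $(i+1)$-pieces are prefixes of a single string of length at most $J+\sqrt J-\rho(v)$.*

**Lemma 9.** *Let $v$ be ordinary in $P$. The words of $v$, with their entries replaced by names, are determined by the key of $v$ in $P$ and $O(\sqrt j\log^2J)$ advice bits.*

*Proof.* Let $j\le h<J$, and consider the bits $b_k$ with $h<k\le d_P$. They are constant on each $i$-bridge. By Lemma 6(c), two edges at a vertex of rank at most $h$ differ in at most $\log(h+1)\le\log J$ of these bits.

If $v$ is ordinary in a grouped child, then $v$ is light. Taking $h=j$, the child's address differs from the key of $v$ in at most $\log J$ positions. Listing them takes $O(\log^2J)$ bits for each of the $O(\sqrt j)$ such children.

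Now consider one of the $O(1)$ tokens used by $v$, with owner $y$. Apart from the address in the code of $y$, its name takes $O(\sqrt j)$ bits, which we put in the advice. An address is present only if $\rho(y)<J$. In that case put $h=\max(\rho(y),j)$. Since $\rho(v)\le\rho(y)$, the key of $v$ covers all positions of this address.

If the token is a solitary child, then $v$ and $y$ belong to a common bridge. If it is a vertex $z$, then each of $v,y$ belongs to a common bridge with $z$, since every bridge of a child contains all the child's apices. Moreover $z$ uses itself, so $\rho(z)\le h$.

In both cases we can pass from $e_v$ to any edge at $y$ through bridges and at most three vertices of rank at most $h$. The address thus differs from the corresponding part of the key in at most $3\log J$ positions, which we list. Finally, $O(1)$ bits per word specify which tokens it contains. ∎

## 5. Layouts

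Define
$$Q_0=2^c,\qquad\kappa_i=2^c(c+1)2^{cQ_i},\qquad Q_{i+1}=(2^i+1)\kappa_iQ_i .$$
Since $Q_i\ge2^i$, we have $Q_{i+1}=2^{O(Q_i)}$. We claim that
$$Q_{i+1}\le\sqrt{\log j_i}\qquad(0\le i<L).\tag{3}$$
For $i=0$ this holds because $j^*$ is large. The inductive step follows from (2):
$$Q_{i+2}\le2^{O(\sqrt{\log j_i})}\le(j_i^{0.1}-1)^{1/2}\le\sqrt{\log j_{i+1}}.$$

A *layout* of an $i$-piece $P$ consists of a height $1\le h_P\le2^{2j_i}$ and sets $S_P(v)\subseteq[Q_i]\times[h_P]$ for $v\in V(P)$. We call the first coordinate the column and the second the row. We require two properties.

* **(L1)** For distinct $u,v$, the sets $S_P(u)$ and $S_P(v)$ meet exactly when $uv\in P$.
* **(L2)** The set of the $p$-th apex is $T_p\times[h_P]$ for some $T_p\subseteq[Q_i]$.

The list $(T_1,\dots,T_{|A_P|})$ is the *type* of the layout. The *grain* of an $i$-piece is $g_P=2^{d_P-3\lceil\log j_i\rceil}$, a positive integer. Also, (P1) gives
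$$|P|\le\delta(2^{d_P}+j_i^7+c)\le2^{3j_i/2}.\tag{4}$$

### 5.1 Level zero

Identify the columns with the subsets of $\{1,\dots,c\}$, and give every edge of $P$ its own row. The *point* of an edge $e$ lies in its row, in the column $\{p:\text{the }p\text{-th apex is an end of }e\}$.

An ordinary vertex receives the points of its edges. An apex receives the whole columns containing the points of its edges. Properties (L1) and (L2) are immediate, and (4) bounds the height.

### 5.2 From level $i$ to level $i+1$

Suppose the children of an $(i+1)$-piece $P$ have layouts. Put $B=2^{2j}$, so that $h_R,g_R\le B$ for each child $R$. Put two children in the same *class* if they have the same type and contain the same apices of $P$. There are at most $\kappa_i$ classes.

**One tape for each class.** Fix a class. Let $(T_1,T_2,\dots)$ be its type, and suppose its children contain $q$ apices of $P$.

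Form the tree of all prefixes of the words $\sigma(R)$ in this class. Its depth is at most $c+1$, and its leaves correspond to the children in the class. Name each non-root node by the name of its last entry. Siblings have distinct names, since two grouped children that are siblings have the same apex list and hence lie in different cells.

Give the leaf for $R$ the size $h_R+g_R$. Working upwards, apply Lemma 5 at each internal node to the nodes immediately below it, and give the internal node the resulting size $\lfloor(1+1/J)s\rfloor$. Composing the offsets gives every node an interval of rows. The root's interval starts at 0, the intervals are nested along the tree, and siblings have disjoint intervals.

Let $\ell$ be the sum of the root sizes over all classes. Then
$$\ell\le(1+1/J)^{c+1}\sum_R(h_R+g_R)\le4B|P| .\tag{5}$$
By (4), all sizes are within the range allowed by Lemma 5.

On the *tape* $[Q_i]\times\mathbb Z_{\ge0}$ of this class, assign sets as follows.

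1. For $p\le q$, the common $p$-th apex of the children receives $T_p\times\mathbb Z_{\ge0}$.
2. For each node of depth $p$ that ends in a vertex $z$ and has interval $I$, the vertex $z$ receives $T_{q+p}\times I$.
3. For each leaf $R$, place the rectangle $[Q_i]\times[h_R]$ at the first row of its interval that is a multiple of $g_R$. Each ordinary vertex $v$ of $R$ receives the corresponding translate of $S_R(v)$.

Inside the rectangle of $R$, these sets form exactly the layout of $R$. Now consider a row outside all the rectangles. The nodes whose intervals contain it lie on the path from the root to some leaf $R$. Every vertex present in this row is an apex of $R$, and has the same columns as in the layout of $R$.

It follows that two vertices meet on the tape exactly when they are adjacent in some child of the class.

**Cutting the tapes.** Round $\lceil\ell/(2^i\kappa_iB)\rceil$ up with error $1/J$, and multiply by $B$. Call the result $H$, and set $h_P=H+B$.

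From a tape with root size $\ell'$, take $\lceil\ell'/H\rceil$ *windows*. For $u=0,1,\dots$, window $u$ is a copy of the $H+B$ rows starting at row $uH$. The sets from rules 1 and 2 are copied to every window that they meet. The sets from rule 3 for a child $R$ are copied only to window $\lfloor x/H\rfloor$, where $x$ is the first row of its rectangle. That window contains the whole rectangle, since $h_R\le B$.

There are at most $\ell/H+\kappa_i\le(2^i+1)\kappa_i$ windows in total. Place them side by side, class by class and in order, in $[Q_{i+1}]\times[h_P]$. Let $S_P(v)$ be the union of everything that $v$ receives.

Every child's layout appears intact, and copying creates no new intersections. So (L1) holds. Apices of $P$ receive sets only by rule 1, so (L2) holds. By (4) and (5), $h_P\le2\ell+3B\le2^{2J}$. Thus we have a layout of $P$.

### 5.3 Area and descriptions

**Lemma 10.** *The layout of the $L$-piece has area $O(n)$. Within it, the rectangle of every piece $P$ starts at a row that is a multiple of $g_P$.*

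*Proof.* For a child $R$ of $P$, the grain $g_R$ divides $B$. Also $B$ divides $H$, and $B$ divides $g_P$ because $d_P\ge J/4$. The alignment follows by induction from the top level.

Let $a_i$ be the total area of the layouts of the $i$-pieces. Then $a_0=2^c|E(G)|=O(n)$. By the choice of $H$,
$$Q_{i+1}h_P\le(1+2^{-i})(1+1/J)Q_i\ell+3BQ_{i+1}.$$
By (P3) and (3), the sum of $Q_ig_R$ over all $i$-pieces is at most $Q_in/j^2\le n/j$. By (P3), there are at most $Jn2^{-J/4}$ pieces at level $i+1$, so the terms $3BQ_{i+1}$ sum to at most $n/J$. Using (5), we get
$$a_{i+1}\le(1+2^{-i})(1+1/J)^{c+2}(a_i+n/j)+n/J .$$
Since $j_i\ge2^i$, this gives $a_L=O(n)$. ∎

Let $v$ be ordinary in an $(i+1)$-piece $P$. Then $S_P(v)$ is the union of a set $S_P^*(v)$ coming from rule 2, and one translate of $S_R(v)$ for each child $R$ in which $v$ is ordinary.

**Lemma 11.** *The set $S_P^*(v)$ and the list of these translation vectors are determined by the key of $v$ in $P$ and $O(j^{0.7})$ advice bits.*

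*Proof.* The tree nodes at which $v$ receives a set are words of $v$. A word ending in $v$ occurs in at most $\kappa_i$ trees, and a word ending in a child occurs in one. By (3), there are $O(\kappa_i+\sqrt j)=O(\sqrt j)$ such nodes.

For each of them, specify its word. Lemma 9 supplies the names along its path from the root. By Lemma 5, another $O(\log J)$ bits determine its interval.

For each node we also specify $H$, the range of windows occupied by its class, and either the column set from rule 2 or the grain from rule 3. Because $H$ is rounded, and by (3), these take $O(\log J)$ bits. They determine the node's contribution to $S_P^*(v)$, or its translation vector. The total advice is $O(\sqrt j\log^2J)=O(j^{0.7})$, by (2). ∎

## 6. Proof of Theorem 2

The constant $j^*$ is now fixed, and implied constants may depend on it. Let $S(v)$ be the set of $v$ in the layout of the $L$-piece $E(G)$. By (L1), these sets represent $G$. Let $\mathcal S_n$ consist of all the sets that arise in this way, over all $G$. We must show that $|\mathcal S_n|=O(n)$. By Lemma 10, fix $N$ with $n\le N=O(n)$ that bounds the final area for every $G$.

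If $v\notin Z_l$, then at each level from $l$ upwards, $v$ belongs to exactly one piece and is ordinary in it. So $S(v)$ is the translate of $S_P(v)$ to the position of the unique $l$-piece $P$ containing $v$.

**Small ranks.** If $\rho(v)\le j_0/2$, then $S(v)$ is one of at most $N$ translates of a subset of $[Q_0]\times[2^{2j_0}]$. As $j_0\le2^{j^*}$, this gives $O(n)$ sets.

**Other ranks.** Fix a rank $\rho>j_0/2$, and let $i$ satisfy $j_i/2<\rho\le j_{i+1}/2$. Write $j=j_i$ and $J=j_{i+1}$. Let $v$ have rank $\rho$, and let $P$ be its unique $(i+1)$-piece. We describe $S(v)$ by giving $d_P$ and the position of $P$, and then applying Lemma 11 recursively.

*Position.* There are at most $2J$ values of $d_P$. If $P$ is not the $L$-piece, then $g_P\le2^{2j_{L-1}}$, which is at most the final height. By Lemma 10, for a given $d_P$ the number of possible positions is at most
$$2N/g_P=O(nJ^32^{-d_P}).$$
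This bound also holds for the $L$-piece, which has one position and satisfies $g_P\le n$ by (P3).

*Keys.* The key of $v$ in $P$ has $d_P-\max(\rho,j)$ bits. If $i\ge1$ and $\rho<j$, then by (K) one string of at most $j+\sqrt j-\rho$ bits supplies its keys in all the $i$-pieces. All other keys are empty, since $\rho\ge j_l$ for $l<i$. The keys therefore take at most $d_P-\rho+\sqrt j$ bits in total.

*Advice.* For $l\le i$, let $D_l$ bound the advice needed, given the keys, to describe $S_R(v)$ for an $l$-piece $R$ in which $v$ is ordinary. We can take $D_0=O(1)$.

For $1\le l\le i$, the vertex $v$ is heavy in $R$, because $\rho>j_{l-1}$. By Lemma 8, it is ordinary in $O(1)$ children of $R$. Specifying $d_R$ selects the required key, and Lemma 11 gives
$$D_l\le C\,(j_{l-1}^{0.7}+D_{l-1}),$$
where $C$ is independent of $j^*$. Since $2Cj_{l-1}\le j_l^{0.1}$, induction yields $D_l\le\max(1,D_0)\,j_l^{0.1}$.

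Finally, $v$ is ordinary in $O(\sqrt j)$ children of $P$. So the advice for $S_P(v)$ has $O(j^{0.7})+O(\sqrt j)\,D_i=O(j^{0.7})$ bits.

Multiply these counts and sum over $d_P$. Since $j<2\rho$, the number of sets assigned to vertices of rank $\rho$ is at most
$$O(nJ^4)\,2^{-\rho+O(j^{0.7})}\le n\,2^{-\rho+O(\rho^{0.7})}.$$
The sum of these bounds over $\rho$ is $O(n)$. This proves Theorem 2. ∎

## 7. Graphs with crossings

Fix $g$ and $k$. Choose $t$ so that graphs of Euler genus at most $g$ are $K_t$-minor-free. The edges of a $(g,k)$-planar graph split into $k+1$ crossing-free sets. So we may enlarge $\delta$, keeping $c=2\delta$, until the bound of $\delta m$ edges holds for these graphs too. They then have orientations with out-degree at most $c$.

Sections 4–6 and the deduction of Theorem 1 use only this edge bound, Lemma 6, and (B1)–(B4). We verify the last two.

**Lemma 6 holds for $(g,k)$-planar graphs.** Its proof needs only a balanced separator satisfying (1). Given positive weights $w$ with total $W$, replace every crossing by a vertex. Each original vertex $v$ has weight $w(v)$ and cost $\sqrt{w(v)}$. A crossing has weight 0 and cost $\sqrt{w(x)}+\sqrt{w(x')}$, where $x,x'$ are the lighter ends of its two edges.

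The lighter end of an edge weighs at most as much as its tail, so the squared costs sum to $O(W)$. Apply Lemma 3, and replace each crossing in the separator by its vertices $x,x'$. This does not increase the cost. Every surviving edge has its whole path outside the first separator, so the new separator is balanced.

**Bridges.** Fix a drawing of $G$ and an orientation with out-degree at most $c$. Form $G^+$ by joining the tails of any two crossing edges, when these tails are distinct and nonadjacent. Drawing each new edge alongside the two crossing edges shows that $G^+$ is $(g,k')$-planar, with $k'$ depending only on $k$. Apply Lemma 6 to $G^+$, and restrict the partitions to $E(G)$. Properties (a)–(c) are preserved.

In the definition of the $i$-bridges of $G$, also link two edges if they cross and both tails lie outside $Z_i$. Properties (B1) and (B2) are immediate. Property (B3) holds because such tails are equal or adjacent in $G^+$, and each meets only one part at every scale above $j_i$.

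For (B4), take each edge with tail $z\in Z_i$, and delete the incidence between $z$ and the bridge containing that edge. This deletes at most $c$ incidences at each $z$.

For each bridge, take the union of its vertices and of its drawn edges with tail outside $Z_i$, and remove the points of $Z_i$. These sets are pairwise disjoint, by the definition of the links. Each is connected or empty, because an edge with tail in $Z_i$ is linked to others only through its head. The empty sets come from bridges consisting of a single edge inside $Z_i$, and these bridges now have degree one in the incidence graph.

Contracting the nonempty sets shows that the remaining incidence graph is a minor of the planarized drawing, with pendant vertices added. It is therefore $K_t$-minor-free, and (B4) holds with $D=c$. This completes the proof of Theorem 1. ∎
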